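\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}{Claim}[Theorem]
\newtheorem{ITheorem}{Theorem}[section]
\newtheorem{ICorollary}[ITheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{IQuestion}[ITheorem]{Question}
\newtheorem*{RQuestion}{Rigidity question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Prep}{\operatorname{Prep}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Sim}{\operatorname{Sim}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\re}{\operatorname{Re}}
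\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Xr}{X_{\mathrm{reg}}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[Endomorphisms with the same canonical height]{Endomorphisms of independent degrees\\ with the same canonical height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider two endomorphisms of a normal projective variety which are polarized by the same line bundle and have multiplicatively independent degrees. We prove that if they have the same canonical height, or merely the same equilibrium measure, then they are quotients of affine maps of a torus torsor over an abelian variety. The dimension is arbitrary and the maps need not commute.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $X$ be a normal complex projective variety of dimension $k\geq 1$ and fix an ample line bundle $L$ on $X$. A morphism $f:X\to X$ is \emph{polarized of degree $d$} if $f^*L\simeq L^{\otimes d}$ and $d\geq 2$. Such a map has a Green current $T_f$, an equilibrium measure $\mu_f$ and a set $\Prep(f)$ of preperiodic points. When it is defined over $\overline{\QQ}$, it also has a canonical height $\hat h_f$.

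Kawaguchi and Silverman \cite{KS} raised the problem of describing the endomorphisms $f,g$ of $\PP^k$ with $\hat h_f=\hat h_g$, and solved it for polynomials and Latt\`es maps in one variable. By the work of Yuan and Zhang \cite{YZ1,YZ2}, the equality $\hat h_f=\hat h_g$ implies $\mu_f=\mu_g$. This paper deals with the case where the degrees $d$ and $e$ are \emph{multiplicatively independent}, that is, $d^i\neq e^j$ for all $i,j\geq1$.

\begin{RQuestion}
Suppose that $f$ and $g$ have multiplicatively independent degrees and that $\mu_f=\mu_g$. Must $f$ and $g$ come from algebraic groups?
\end{RQuestion}

The basic examples on $\PP^1$ are the power maps, the Chebyshev polynomials and the Latt\`es maps. For $k=1$ the answer is affirmative. This is due to Ritt \cite{Ri} and Eremenko \cite{Er} for commuting maps, and follows from Levin \cite{Le} and Levin--Przytycki \cite{LP} in general. For \emph{commuting} endomorphisms of $\PP^k$ it was obtained by Dinh and Sibony \cite{DS}. As far as we know, the question has remained open without commutativity in every dimension $k\geq2$.

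To state our answer, let $\TT\simeq(\CC^\times)^b$ be a torus and let $M$ be a $\TT$-torsor over an abelian variety $Y$. Either $\TT$ or $Y$ may be a point. A morphism $\psi:M\to M$ is called \emph{affine} if it covers a translate of an isogeny of $Y$ and $\psi(tm)=\beta(t)\psi(m)$ for an isogeny $\beta$ of $\TT$. A \emph{uniformization} of $X$ is a morphism
\[
\pi: M\longrightarrow M/F\hookrightarrow X,
\]
where $F$ is a finite group of affine automorphisms and the second arrow is an open immersion. We say that $f$ \emph{lifts} through $\pi$ if $f\circ\pi=\pi\circ\psi$ for some affine $\psi$. We call $f$ \emph{exceptional} if it lifts through some uniformization.

\begin{ITheorem}\label{thm:main}
Let $f$ and $g$ be polarized endomorphisms of $(X,L)$ with multiplicatively independent degrees. If $\mu_f=\mu_g$, then $f$ and $g$ lift through one and the same uniformization of $X$. Every polarized endomorphism of $(X,L)$ with equilibrium measure $\mu_f$ lifts through it as well.
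\end{ITheorem}

Non-trivial torsors do occur, already on $\PP^2$ (Example~\ref{ex:torsor}). The theorem has the following arithmetic consequence.

\begin{ICorollary}\label{cor:main}
Let $f$ and $g$ be polarized endomorphisms of $(X,L)$ with multiplicatively independent degrees, and assume that $f$ is not exceptional.
\begin{enumerate}
\item $\Prep(f)\cap\Prep(g)$ is not Zariski dense in $X$.
\item If $X$, $L$, $f$ and $g$ are defined over $\overline{\QQ}$, then there is $\epsilon>0$ such that $\{x\in X(\overline{\QQ})\mid \hat h_f(x)+\hat h_g(x)\leq\epsilon\}$ is not Zariski dense.
\end{enumerate}
In particular, the degrees of all polarized endomorphisms which have the same preperiodic points, or the same canonical height, as a non-exceptional $f$ are powers of a single integer.
\end{ICorollary}

Theorem~\ref{thm:main} is deduced from a local statement about one endomorphism. Let $J_f$ be the support of $\mu_f$ in the smooth locus $\Xr$.

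\begin{ITheorem}\label{thm:local}
Let $U\subseteq\Xr$ be a connected open set meeting $J_f$. Suppose that there are holomorphic maps $\tau_j:U\to X$ $(j\geq1)$ with $\tau_j^*T_f=t_jT_f$, where the $t_j$ are pairwise distinct and lie in a compact subset of $\RR_{>0}$. Then there is a uniformization of $X$ through which every polarized endomorphism with Green current $T_f$ lifts.
\end{ITheorem}

The proof rescales the symmetries of $T_f$ at a repelling periodic point, where they become elements of a Lie group of polynomial automorphisms. We choose the point so that its orbit under this group has the largest possible dimension. This makes $J_f$ locally homogeneous. A comparison of volumes then determines $T_f$ explicitly, and the explicit formula shows that all its local symmetries are global.

Several ideas come from earlier work. Normal families of local symmetries were used in dimension one by Levin \cite{Le} (see also \cite{DFG}). The use of Poincar\'e maps and of continuous symmetries of the Green function follows \cite{Er} and \cite{DS}. Bounded lifts to the cone go back to Ueda \cite{Ue}. The rescaling is a form of the scaling method surveyed in \cite{Be}, and our groups are made of sub-resonance polynomials in the sense of \cite{GK}.

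We do not treat multiplicatively dependent degrees, so that part of the problem of Kawaguchi and Silverman is not solved here. Products suggest the following formulation of it.

\begin{IQuestion}
If $\mu_f=\mu_g$, is there a rational fibration of $X$, equivariant for $f$ and $g$, whose general fibers admit uniformizations and on whose base $f^i\circ g^j=f^l$ for some $i,j,l\geq1$?
\end{IQuestion}

\subsection*{Conventions and terminology}
\renewcommand{\thesubsubsection}{\arabic{subsubsection}}
We collect here our notation and the main results that we quote.

\subsubsection{}\label{CT:current}
We put $dd^c=(\sqrt{-1}/\pi)\partial\bar\partial$. A \emph{continuous positive current} on a complex manifold is a closed positive $(1,1)$-current $S$ with continuous local potentials. It can be pulled back by any holomorphic map, and the pull-back is continuous for locally uniform convergence of maps. In dimension $k$, $S^k$ is a Radon measure without mass on proper analytic subsets \cite{BT}.

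\subsubsection{}\label{CT:Green}
Replacing $L$ by a power, we embed $X$ in a projective space by $L$. Let $\widehat X$ be the affine cone without its vertex, and let $\omega$ be the Fubini--Study form. Then
\[
T_f=\lim_{n\to\infty} d^{-n}(f^n)^*\omega=\omega+dd^c\varphi
\]
with $\varphi$ continuous on $X$, and $f^*T_f=dT_f$. The measure $\mu_f$ is $T_f^k$ divided by its mass. The function $G=\log\Vert\cdot\Vert+\varphi$ on $\widehat X$ is the Green function. If $\Psi$ is a holomorphic map from a manifold to $X$ and $\widehat\Psi$ is a local lift to $\widehat X$, then $\Psi^*T_f=dd^c(G\circ\widehat\Psi)$ is a continuous positive current. In Sections~1 and~2 and in Subsection~\ref{subsec:unif}, $f$ is fixed and we write $T=T_f$ and $J=J_f$.

\subsubsection{}\label{CT:repelling}
The repelling periodic points of $f$ which belong to $J_f$ are dense in $J_f$. See \cite{BD} for $\PP^k$. In general this follows from \cite{DNT}, applied on a resolution of $X$: for a meromorphic self-map with dominant topological degree, the repelling periodic points in the support of the equilibrium measure are equidistributed.

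\subsubsection{}\label{CT:YZ}
Let $f$ and $g$ be polarized endomorphisms of $(X,L)$.
\begin{enumerate}
\item[(a)] If $\mu_f=\mu_g$, then $T_f=T_g$. This is Calabi's uniqueness theorem for semipositive metrics on an ample line bundle (see \cite{YZ1}).
\item[(b)] If $\Prep(f)\cap\Prep(g)$ is Zariski dense, then $\mu_f=\mu_g$ \cite{YZ1,YZ2}.
\item[(c)] Over a number field, the Galois orbits of a generic sequence $(x_n)$ with $\hat h_f(x_n)\to0$ are equidistributed with respect to $\mu_f$ \cite{Yu}.
\end{enumerate}

\subsubsection{}
For a holomorphic vector field $Z$, its flow is denoted by $\exp(\tau Z)$. For a continuous real function $u$, we write $Z\cdot u$ for the derivative of $u\circ\exp(tZ)$ at $t=0$, with $t$ real, in the sense of distributions. Lie algebras of vector fields are regarded as real Lie algebras.

\section{Preliminaries}
This section contains two elementary tools: a compactness property of maps which preserve the Green current up to a factor, and estimates for weighted dilations.

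\subsection{Similarities}
Let $\Omega$ be a connected complex manifold with a continuous positive current $S$. A holomorphic map $\Psi:\Omega\to X$ is a \emph{similarity of ratio $\lambda>0$} if $\Psi^*T=\lambda S$. A point of $\Omega$ is \emph{regular} for $\Psi$ if $\Psi$ maps a neighborhood of it biholomorphically onto an open subset of $\Xr$. A regular point belongs to $\Supp(S^k)$ if and only if its image belongs to $J$.

\begin{Lemma}\label{lem:normal}
\begin{enumerate}
\item A sequence of similarities whose ratios tend to $\lambda>0$ has a subsequence converging locally uniformly to a similarity of ratio $\lambda$.
\item If $\dim\Omega=k$ and $S^k\neq0$, then the non-regular points of a similarity form a proper analytic subset. Hence the regular points are dense in $\Supp(S^k)$.
\item A holomorphic map $\Psi:\CC\to X$ with $\Psi^*T=0$ is constant.
\end{enumerate}
\end{Lemma}

\begin{proof}
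Suppose that $\Omega$ is a ball or an affine space, and write $S=dd^cu$. A similarity has a lift $\widehat\Psi:\Omega\to\widehat X$, and $G\circ\widehat\Psi-\lambda u=\re h$ with $h$ holomorphic. Replacing $\widehat\Psi$ by $e^{-h}\widehat\Psi$, we get
\begin{equation}\label{eqn:lift}
G\circ\widehat\Psi=\lambda u,\qquad \bigl|\log\Vert\widehat\Psi\Vert-\lambda u\bigr|\leq\sup|\varphi|.
\end{equation}
Now (1) follows from Montel's theorem, and (3) from Liouville's theorem with $u=0$.

For (2) it suffices to show that $\Psi$ has rank $k$ somewhere. Otherwise, outside a proper analytic subset, $\Psi$ factors locally through a manifold of dimension less than $k$. Then $S^k$ vanishes outside this subset, so $S^k=0$.
\end{proof}

\subsection{Weighted dilations}
Fix positive real numbers $w_1,\ldots,w_k$ and put
\[
\Delta_t(z_1,\ldots,z_k)=(t^{w_1}z_1,\ldots,t^{w_k}z_k)\qquad(t>0).
\]
Let $V_w\subseteq\CC^k$ be the span of the coordinate axes of weight $w$. Let $E_v$ be the finite dimensional space of polynomials $p$ with $p\circ\Delta_t=t^vp$.

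A polynomial map $\CC^k\to\CC^k$ is \emph{sub-resonant} if its $i$-th component lies in $\bigoplus_{v\leq w_i}E_v$ for all $i$. This component is then the sum of a linear form in the variables of weight $w_i$ and a polynomial in the variables of smaller weight. So the Jacobian is constant, and if it is not zero, the map has a sub-resonant inverse.

The invertible sub-resonant maps form a Lie group $\Pol$. Its Lie algebra is $\bigoplus_{w\geq0}\fp_w$, where $\fp_w$ consists of the polynomial vector fields that send each $E_v$ into $E_{v-w}$. The ideal $\bigoplus_{w>0}\fp_w$ is the Lie algebra of a normal unipotent subgroup, and the flows of its elements are polynomial in time. The elements of $\fp_0$ vanish at $0$, and $Z(0)\in V_w$ for $Z\in\fp_w$.

For $q>1$, a \emph{$q$-dilation} is an element $A\in\Pol$ which commutes with all $\Delta_t$ and whose derivative at $0$ has only eigenvalues of modulus $q^w$ on each $V_w$.

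\begin{Lemma}\label{lem:dilation}
Let $A$ be a $q$-dilation.
\begin{enumerate}
\item The eigenvalues of $A^*$ have modulus $q^v$ on $E_v$, and modulus $q^{-w}$ on $\fp_w$.
\item Let $\epsilon>0$. If $m\to\infty$ and $0\leq(1+\epsilon)n\leq m$, then $A^{-m}\circ\Delta_q^n\to0$ locally uniformly.
\item Let $\sigma_j$ be uniformly bounded holomorphic maps from a neighborhood of $0$ to $\CC^k$, and let $n_j\to\infty$. If $A^{n_j}\sigma_jA^{-n_j}$ converges uniformly near $0$, then its limit is sub-resonant.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Filter $E_v$ by the order of vanishing at $0$. On the graded pieces, $A^*$ acts through the derivative of $A$ at $0$, which gives the first assertion. On $\fp_w\subseteq\bigoplus_i\operatorname{Hom}(E_{w_i},E_{w_i-w})$ it acts by conjugation, which gives the second.

(2) By (1), the norm of $(A^{\pm n})^*$ on $E_v$ is $O(n^Cq^{\pm nv})$, where $C$ depends on $v$. So the $i$-th component of $A^{-m}\Delta_q^n$ is $O(m^Cq^{(n-m)w_i})$.

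(3) The $i$-th component of $A^{n}\sigma_jA^{-n}$ is $(A^{-n})^*\sigma_j^*(A^n)^*z_i$. By Cauchy's estimates, the part of weight $v$ of its Taylor series is $O(n^{C}q^{n(w_i-v)})$, uniformly in $j$. This tends to $0$ if $v>w_i$.
\end{proof}

\section{The Green current at a repelling periodic point}

Let $x\in J$ be a repelling point of period $p$, and put $q=d^p$. Let $a_1,\ldots,a_k$ be the eigenvalues of the derivative of $f^p$ at $x$, and define weights by $|a_i|=q^{w_i}$. By the Poincar\'e--Dulac theorem (see \cite{Be}), there is a chart $\Phi$ centered at $x$ in which $f^p$ is a polynomial map $A$ whose $i$-th component involves only monomials $z^\alpha$ with $a^\alpha=a_i$. Thus $A$ is a $q$-dilation. The formula $\Phi=f^{pn}\circ\Phi\circ A^{-n}$ extends $\Phi$ to the \emph{Poincar\'e map}
\[
\Phi:\CC^k\to X,\qquad f^p\circ\Phi=\Phi\circ A.
\]
We fix a ball $B$ around $0$ on which $\Phi$ is a chart, and set
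\[
S=\Phi^*T,\qquad \Sigma=\Supp(S^k).
\]
Then $A^*S=qS$ and $0\in\Sigma$. By (3) of Lemma~\ref{lem:normal},
\begin{equation}\label{eqn:nonull}
c^*S\neq0\quad\text{for every non-constant holomorphic $c:\CC\to\CC^k$ with $c(0)=0$.}
\end{equation}
Our aim is to determine $S$ under the hypothesis of Theorem~\ref{thm:local}.

\subsection{The group of polynomial similarities}
A holomorphic map $\sigma$ from an open subset of $\CC^k$ to $\CC^k$ with $\sigma^*S=\lambda S$ is also called a similarity of ratio $\lambda$. The similarities in $\Pol$ form a closed subgroup $\Sim$, on which the ratio is a continuous homomorphism $\lambda:\Sim\to\RR_{>0}$. We put
\[
\Iso=\operatorname{Ker}(\lambda),\qquad O=\Iso\cdot\,0\subseteq\Sigma.
\]

\begin{Lemma}\label{lem:converge}
Let $\sigma_j$ be similarities on a neighborhood of $z\in\CC^k$, with ratios in a compact subset of $\RR_{>0}$. If $z_j\to z$ and $\sigma_j(z_j)$ is bounded, then a subsequence of $\sigma_j$ converges uniformly near $z$.
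\end{Lemma}

\begin{proof}
After composing with a fixed power of $A^{-1}$ and passing to a subsequence, $\sigma_j(z_j)$ tends to a point of $B$. By Lemma~\ref{lem:normal} we may assume that $\Phi\sigma_j$ converges. Then, for large $j$, the maps $\Phi\sigma_j$ send a fixed ball around $z$ into a fixed compact subset of $\Phi(B)$. The identity $\sigma_j=(\Phi|_B)^{-1}\Phi\sigma_j$ holds near $z_j$, hence on this ball.
\end{proof}

\begin{Proposition}\label{prop:group}
\begin{enumerate}
\item For compact sets $Q\subset\CC^k$ and $I\subset\RR_{>0}$, the set of $\gamma\in\Sim$ with $\lambda(\gamma)\in I$ and $\gamma(Q)\cap Q\neq\emptyset$ is compact. In particular $\Iso$ acts properly, and its orbits are closed submanifolds.
\item Let $D\in\Sim$ be a $q$-dilation. Let $\sigma_j$ be uniformly bounded similarities on a ball around $0$, whose ratios tend to $t>0$. If $n_j\to\infty$ and $D^{n_j}\sigma_j(0)$ is bounded, then a subsequence of $D^{n_j}\sigma_jD^{-n_j}$ converges uniformly near $0$ to an element of $\Sim$ of ratio $t$.
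\end{enumerate}
\end{Proposition}

\begin{proof}
(1) By Lemma~\ref{lem:converge}, a sequence in this set has a subsequence converging on some ball. Its coefficients converge, so its limit is a sub-resonant similarity on $\CC^k$. The Jacobian of the limit is not zero by (2) of Lemma~\ref{lem:normal}.

(2) Put $\sigma_j'=D^{n_j}\sigma_jD^{-n_j}$. By Lemmas~\ref{lem:converge} and~\ref{lem:dilation}, a subsequence converges near $0$ to a sub-resonant map $\gamma$. The domains of the $\sigma'_j$ exhaust $\CC^k$. So we may also assume that $\Phi\sigma_j'$ converges to a similarity $\Psi:\CC^k\to X$ of ratio $t$. Then $\Psi=\Phi\gamma$ near $0$, hence everywhere. Therefore $\gamma^*S=tS$ on $\CC^k$, and $\gamma$ is invertible as in (1).
\end{proof}

The next lemma shows that $\Sim$ accounts for the motion of the origin under all local similarities near the identity, polynomial or not.

\begin{Lemma}\label{lem:orbit}
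Let $\sigma_j$ be similarities on a ball around $0$ which converge uniformly to the identity. Then $\sigma_j(0)\in O$ for all large $j$.
\end{Lemma}

\begin{proof}
The ratios tend to $1$, because $S\neq0$ near $0$. Suppose, after passing to a subsequence, that $\sigma_j(0)\notin O$ for all $j$. The $\Iso$-orbit of $\sigma_j(0)$ is closed and does not contain $0$. So there is a largest integer $n_j$ such that this orbit meets $A^{-n_j}(B)$, and $n_j\to\infty$ since $\sigma_j(0)\to0$.

Choose $\kappa_j\in\Iso$ with $\kappa_j\sigma_j(0)\in A^{-n_j}(B)$. The $\kappa_j$ stay in a compact set by properness. As $A$ normalizes $\Iso$ and $n_j$ is maximal,
\[
A^{n_j}\kappa_j\sigma_j(0)\in B\setminus W,\qquad\text{where }W=\Iso\cdot A^{-1}(B).
\]
Apply (2) of Proposition~\ref{prop:group} to $\kappa_j\sigma_j$. Since $W$ is open, we obtain $\gamma\in\Iso$ with $\gamma(0)\notin W$. This is absurd, because $O\subseteq W$.
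\end{proof}

\subsection{Homogeneity}

\begin{Proposition}\label{prop:homog}
Under the hypothesis of Theorem~\ref{thm:local}, there is a repelling periodic point $x\in J$ for which $\Sigma=O$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:normal} we may assume that $t_j\to t$, that $t_j\neq t$, and that $\tau_j$ converges to a similarity $\tau$ with a regular point in $J\cap U$. On a neighborhood $U'$ of this point, the maps $\sigma_j=\tau^{-1}\tau_j$ are defined for large $j$, and
\[
\sigma_j\to\id,\qquad \sigma_j^*T=\lambda_jT,\qquad \lambda_j=t_j/t\neq1.
\]
For every repelling periodic point $y\in J\cap U'$, fix a Poincar\'e map $\Phi_y$ and let $O_y$ be the corresponding orbit. Among these points choose $x$ with $\dim O_x$ maximal. Notation without subscripts refers to $x$.

\begin{Claim}
The identity component $\Sim^\circ$ satisfies $\lambda(\Sim^\circ)=\RR_{>0}$.
\end{Claim}

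\begin{proof}
Read $\sigma_j$ in the chart $\Phi$. For large $j$, Lemma~\ref{lem:orbit} gives $\kappa_j\in\Iso$ such that $\kappa_j\sigma_j$ fixes $0$. Fix $j$ and apply (2) of Proposition~\ref{prop:group} to the sequence $A^n\kappa_j\sigma_jA^{-n}$. We find that the stabilizer $\Sim_0$ of the origin contains an element of ratio $\lambda_j$. So the subgroup $\lambda(\Sim_0)$ of $\RR_{>0}$ is not discrete. It is closed by (1) of the same proposition, hence equal to $\RR_{>0}$. Since $\Sim$ has countably many components, $\lambda$ is not trivial on $\Sim^\circ$.
\end{proof}

\begin{Claim}
If $z\in B$ and $y=\Phi(z)$ is a repelling periodic point in $J\cap U'$, then $z\in O$.
\end{Claim}

\begin{proof}
Let $\theta=\Phi_y^{-1}\circ\Phi$, a biholomorphic germ sending $z$ to $0$. When $\gamma\in\Sim$ tends to the identity, $\theta\gamma\theta^{-1}$ is a similarity of $\Phi_y^*T$ which tends to the identity on a fixed ball. By Lemma~\ref{lem:orbit} at the point $y$, we have $\theta(\gamma z)\in O_y$ for all $\gamma$ near the identity. Hence
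\[
\dim(\Sim\cdot z)\leq\dim O_y\leq\dim O.
\]
On the other hand, $\dim(\Iso\cdot z)=\dim(\Iso\cdot A^{-n}z)\geq\dim O$ for large $n$, because the dimension of orbits is lower semicontinuous. Thus the orbits of the normal subgroup $\Iso^\circ$ in $\Sim^\circ\cdot z$ are open, and so $\Sim^\circ\cdot z=\Iso^\circ\cdot z$.

By the previous claim, $A^{-n}\in\Iso\cdot\Sim^\circ$. Therefore $A^{-n}z\in\Iso\cdot z$ for all $n$. This orbit is closed, so it contains $0$.
\end{proof}

The set $O$ is closed and repelling periodic points are dense in $J$. Hence $O$ contains a neighborhood of $0$ in $\Sigma$. Both $O$ and $\Sigma$ are invariant under $A$, so they coincide.
\end{proof}

\subsection{An explicit formula for the Green current}
For the rest of Section~2 we assume that $\Sigma=O$. Hermitian forms are linear in the first variable.

\begin{Theorem}\label{thm:form}
After a change of coordinates commuting with $\Delta_t$, we have $\CC^k=\CC^a\times\CC^b$, with coordinates $z$ of weight $1/2$ and $\zeta$ of weight $1$, and the following hold.
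\begin{enumerate}
\item There is a $b$-tuple $H$ of Hermitian forms on $\CC^a$ such that the maps
\begin{equation}\label{eqn:N}
(z,\zeta)\mapsto\bigl(z+v,\ \zeta+2H(z,v)+H(v,v)+\sqrt{-1}\,s\bigr)\qquad(v\in\CC^a,\ s\in\RR^b)
\end{equation}
form a subgroup $N$ of $\Iso$, which is normal in $\Sim$. It acts simply transitively on $\Sigma=\{r=0\}$, where $r(z,\zeta)=\re\zeta-H(z,z)$.
\item There are a positive definite Hermitian form $H_0$ on $\CC^a$ and a compact convex set $P\subset\RR^b$, with non-empty interior and barycenter $0$, such that
\[
S=dd^cu,\qquad u=H_0(z,z)+\nu(r(z,\zeta)),\qquad \nu(s)=\max_{m\in P}\langle m,s\rangle.
\]
\end{enumerate}
In particular, $\Delta_t$ belongs to $\Sim$ and has ratio $t$.
\end{Theorem}

\begin{proof}
The Lie algebra $\mathfrak k$ of $\Iso$ is stable under $A^*$. By (1) of Lemma~\ref{lem:dilation}, it is the sum of the spaces $\mathfrak k\cap\fp_w$. Put $\fn_w=\mathfrak k\cap\fp_w$ for $w>0$, $\fn=\bigoplus_{w>0}\fn_w$ and $N=\exp\fn$. This is a closed, simply connected, nilpotent group, and it is normal in $\Sim$.

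The stabilizer of $0$ in $N$ is compact, hence trivial. In particular $Z\mapsto Z(0)$ embeds $\fn_w$ in $V_w$. As $\fp_0$ vanishes at $0$, the orbit $N\cdot0$ contains a neighborhood of $0$ in $O$. It is $A$-invariant, so $N$ acts simply transitively on $O=\Sigma$.

\begin{Claim}\label{claim:upper}
If $w>1$, then $\fn_w=0$. If $w>1/2$, then the image of $\fn_w$ in $V_w$ contains no complex line.
\end{Claim}

\begin{proof}
Let $Z\in\fn_w\setminus\{0\}$ and put $c(\tau)=\exp(\tau Z)(0)$ for $\tau\in\CC$. Then $c(t^w\tau)=\Delta_tc(\tau)$. Fix $\epsilon>0$ and let $R=q^{nw}$ and $m=\lceil(1+\epsilon)n\rceil$. By (2) of Lemma~\ref{lem:dilation}, $A^{-m}c$ sends the disc $\{|\tau|\leq R\}$ into $B$ for large $n$. On $B$ the current $S$ has a bounded potential. Jensen's formula therefore gives
\[
\int_{|\tau|\leq R/2}c^*S=q^m\int_{|\tau|\leq R/2}(A^{-m}c)^*S=O(q^m)=O\bigl(R^{(1+\epsilon)/w}\bigr).
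\]
The measure $c^*S$ is not zero by \eqref{eqn:nonull}, and it is invariant under real translations. So the left side grows at least like $R$, and $w\leq1$.

Now suppose that $w>1/2$ and that $Z'\in\fn_w$ satisfies $Z'(0)=\sqrt{-1}Z(0)$. We have $[Z,Z']\in\fn_{2w}=0$. The field $Z'-\sqrt{-1}Z$ commutes with $Z$ and vanishes at $0$, so it vanishes along $c$. Hence $\exp(tZ')c(\tau)=c(\tau+\sqrt{-1}t)$, and $c^*S$ is invariant under all translations. The left side then grows like $R^2$, which contradicts $w>1/2$.
\end{proof}

\begin{Claim}
$\CC^k=V_{1/2}\oplus V_1$. The image of $\fn_{1/2}$ is $V_{1/2}$, and the image of $\fn_1$ is a real form of $V_1$.
\end{Claim}

\begin{proof}
The measure $S^k$ is $N$-invariant and is carried by $\Sigma\simeq N$, so it is a Haar measure. The map $A$ multiplies it by $q^k$. It also acts on $N$ by conjugation, with eigenvalues of modulus $q^w$ on $\fn_w$. Therefore
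\[
\sum_w w\dim_{\RR}\fn_w=k=\sum_w\dim_{\CC}V_w.
\]
By Claim~\ref{claim:upper}, $\dim_\RR\fn_w$ is at most $2\dim_\CC V_w$ for $w\leq1/2$, at most $\dim_\CC V_w$ for $1/2<w\leq1$, and zero for $w>1$. So each term on the left is at most the corresponding term on the right, and equality must hold for all $w$. If $V_w\neq0$, this is possible only in the two cases stated.
\end{proof}

We prove (1). Choose $\zeta$ so that $\fn_1$ generates the translations of $\zeta$ by $\sqrt{-1}\RR^b$. The elements of $\fn_{1/2}$ are
\[
Z_v=v\,\partial_z+\ell(z,v)\,\partial_\zeta\qquad(v\in\CC^a),
\]
where $\ell$ is $\CC$-linear in $z$ and $\RR$-linear in $v$. The condition $[Z_v,Z_{v'}]\in\fn_1$ says that $\re\ell$ is symmetric. So $\re\ell(z,v)$ is the derivative in the direction $v$ of an $\RR^b$-valued real quadratic form. We write this form as $H(z,z)+\re Q(z)$, with $H$ Hermitian and $Q$ holomorphic.

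After replacing $\zeta$ by $\zeta-Q(z)$, we have $\ell(z,v)=2H(z,v)$. Integration gives \eqref{eqn:N}. The orbits of $N$ are then the fibers of $r$, and (1) follows.

\begin{Claim}
$S$ has a potential of the form $u=H_0(z,z)+\nu(r)$, where $H_0$ is Hermitian, $\nu$ is convex and $u\circ A-qu\in\re E_1$.
\end{Claim}

\begin{proof}
Start with any potential $u$ on $\CC^k$. Then $u\circ A-qu=\re h$ with $h$ entire. The operator $A^*-q$ is invertible on $E_0$ and $E_{1/2}$. Let $h'$ be the part of $h$ of weight at least $3/2$. On compact sets $h'\circ A^{-n}=O(n^Cq^{-3n/2})$, so the series $\sum_{n\geq1}q^{n-1}h'\circ A^{-n}$ converges, and $A^*-q$ sends its sum to $h'$. Thus we can change $u$ so that $h\in E_1$.

For $Z\in\fn_w$, the distribution $Z\cdot u$ is pluriharmonic, and
\[
(Z\cdot u)\circ A=q\,(A^*Z)\cdot u+\re\bigl((A^*Z)h\bigr).
\]
The last term has weight $1-w$. Let $\beta_v(Z)\in\re E_v$ be the part of weight $v$ of $Z\cdot u$. For $v\neq1-w$ we get $A^*\circ\beta_v=\beta_v\circ(qA^*)$. The eigenvalues of $A^*$ on $\re E_v$ have modulus $q^v$, and those of $qA^*$ on $\fn_w$ have modulus $q^{1-w}$. Hence $\beta_v=0$, that is, $Z\cdot u\in\re E_{1-w}$.

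For $Z\in\fn_1$, the function $Z\cdot u$ is therefore constant. Subtracting from $u$ a linear form in $\im\zeta$, we make these constants zero. Next, $Z_v\cdot u$ is an $\RR$-bilinear form in $(z,v)$. It is symmetric because $[Z_v,Z_{v'}]\cdot u=0$. As above, it is the derivative of some $H_0(z,z)+\re Q_0(z)$. Subtract $\re Q_0$ from $u$. Then $u-H_0$ is $N$-invariant, so it equals $\nu\circ r$ for a continuous function $\nu$. Restriction to $z=0$ shows that $\nu$ is convex.
\end{proof}

It remains to identify $\nu$ and to prove that $H_0$ is positive definite. We have $A(0,\zeta)=(0,A_2\zeta)$, where $A_2$ is a real matrix since $A$ preserves $\fn_1$. Its eigenvalues have modulus $q$. By the last claim,
\begin{equation}\label{eqn:nu}
\nu(A_2s)=q\nu(s)+\langle m_0,s\rangle
\end{equation}
for some $m_0\in\RR^b$. In particular $\nu(0)=0$. Let $P$ be the subdifferential of $\nu$ at $0$. Then ${}^tA_2P=qP+m_0$, and
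\begin{equation}\label{eqn:tangent}
\nu(s)=\max_{m\in P}\langle m,s\rangle+o(|s|)\qquad(s\to0).
\end{equation}

Suppose that $P$ has empty interior. The vectors $s$ for which $\langle\cdot,s\rangle$ is constant on $P$ then form a non-zero $A_2$-invariant subspace. Take $s\neq0$ in a minimal invariant subspace of it, so that $q^nA_2^{-n}s$ is bounded. By \eqref{eqn:nu} and \eqref{eqn:tangent}, for every $t\in\RR$,
\[
\nu(ts)+\nu(-ts)=q^n\bigl(\nu(tA_2^{-n}s)+\nu(-tA_2^{-n}s)\bigr)\longrightarrow0.
\]
Thus $\nu$ is linear on $\RR s$, and $u$ is harmonic on the line $\CC\cdot(0,s)$. This contradicts \eqref{eqn:nonull}. So $P$ has interior points.

A linear form in $r$ is the sum of an element of $\re E_1$ and a Hermitian form in $z$. Hence, changing $u$ and $H_0$, we may assume that $P$ has barycenter $0$. Then $m_0=0$, and ${}^tA_2/q$ preserves $P$, so it lies in a compact group. Choose $n\to\infty$ along a sequence with $(A_2/q)^n\to1$. From $\nu(s)=q^n\nu(A_2^{-n}s)$ and \eqref{eqn:tangent} we obtain $\nu(s)=\max_{m\in P}\langle m,s\rangle$. Note that $\nu(s)>0$ for $s\neq0$.

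Finally let $v\in\CC^a\setminus\{0\}$. For $|\tau|\leq1$,
\[
u(\tau v,H(v,v))=|\tau|^2H_0(v,v)+(1-|\tau|^2)\,\nu(H(v,v)).
\]
This function is subharmonic, so $H_0(v,v)\geq\nu(H(v,v))\geq0$. If $H_0(v,v)=0$, then $H(v,v)=0$, and $u$ vanishes on $\CC\cdot(v,0)$. This is again excluded by \eqref{eqn:nonull}.
\end{proof}

\subsection{Extension of local similarities}

\begin{Theorem}\label{thm:extend}
Every biholomorphic germ of similarity at a point of $\Sigma$ is the germ of an element of $\Sim$.
\end{Theorem}

\begin{proof}
The tangent bundle of $\Sigma$ splits as $\mathcal H\oplus\mathcal V$. Here $\mathcal H$ is the maximal complex subbundle, which projects isomorphically onto $\CC^a$, and $\mathcal V=\{(0,\sqrt{-1}s)\mid s\in\RR^b\}$. We give $\Sigma$ the Riemannian metric for which these bundles are orthogonal, the metric on $\mathcal H$ is $H_0$, and the metric on $\mathcal V$ is $s\mapsto\int_P\langle m,s\rangle^2dm$.

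\begin{Claim}
A biholomorphic germ of similarity $\sigma$ of ratio $1$ at a point of $\Sigma$ induces a local isometry of $\Sigma$, which preserves $\mathcal H$ and $\mathcal V$.
\end{Claim}

\begin{proof}
The map $\sigma$ preserves $\Sigma=\Supp(S^k)$, and hence $\mathcal H$. We have $u\circ\sigma=u+\re h$ with $h$ holomorphic. At a point of $\Sigma$, the one-sided derivative of $u$ in the direction $\xi\in\CC^k$ is
\[
dH_0(\xi)+\nu(dr(\xi)).
\]
This is the support function of the convex set $dH_0+{}^t(dr)P$, whose barycenter is $dH_0$. Barycenters are compatible with translations and linear isomorphisms. Hence, at every point of $\Sigma$,
\begin{equation}\label{eqn:first}
d(H_0\circ\sigma)=dH_0+d\re h,\qquad \nu\circ dr\circ d\sigma=\nu\circ dr.
\end{equation}

The first identity holds on the whole of $\CC^k$, so it also holds with $d^c$ in place of $d$. Restrict the resulting $1$-forms to $\Sigma$ and differentiate. We find that $\sigma$ preserves $\eta=(dd^cH_0)|_\Sigma$. Since $H_0$ is definite, the kernel of $\eta$ is $\mathcal V$. Thus $\sigma$ preserves $\mathcal V$, and also the metric on $\mathcal H$.

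On $\mathcal V$ the derivative of $\sigma$ at a given point is a real matrix $C$. By complex linearity, $d\sigma(0,s)=(0,Cs)$. The second identity in \eqref{eqn:first} gives $\nu(Cs)=\nu(s)$. So ${}^tCP=P$, and the metric on $\mathcal V$ is preserved too.
\end{proof}

Let $\sigma$ be the given germ. Composing it with elements of $N$ and with some $\Delta_t$, we may assume that it fixes $0$ and has ratio $1$. By the claim, its derivative at $0$ preserves $V_{1/2}$ and $V_1$, so it commutes with $\Delta_q$.

Apply (2) of Proposition~\ref{prop:group} with $D=\Delta_q$. A limit $\gamma\in\Iso$ of $\Delta_q^n\sigma\Delta_q^{-n}$ fixes $0$ and has the same derivative there as $\sigma$. Then $\gamma^{-1}\sigma$ is a local isometry of $\Sigma$ tangent to the identity at $0$, so it is the identity on $\Sigma$ near $0$. No proper analytic subset contains a neighborhood of $0$ in $\Sigma$ (Conventions and terminology~\ref{CT:current}). Hence $\sigma=\gamma$.
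\end{proof}

\section{Endomorphisms of independent degrees}
We now pass from the structure of $S$ to that of $X$, and prove the results of the Introduction.

\subsection{Uniformization}\label{subsec:unif}
Assume the hypothesis of Theorem~\ref{thm:local}. Choose $x$ as in Proposition~\ref{prop:homog} and keep the notation of Theorem~\ref{thm:form}. We put
\[
\Gamma=\{\gamma\in\Iso\mid\Phi\circ\gamma=\Phi\},\qquad\Lambda=\Gamma\cap N.
\]

\begin{Lemma}\label{lem:lattice}
\begin{enumerate}
\item Two regular points of $\Phi$ with the same image in $J$ lie in the same $\Gamma$-orbit.
\item $\Lambda$ is a cocompact lattice in $N$, and $F=\Gamma/\Lambda$ is finite.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Both points lie in $\Sigma$. The branch of $\Phi^{-1}\circ\Phi$ sending one to the other is a similarity of ratio $1$. It extends to an element of $\Iso$ by Theorem~\ref{thm:extend}, and this element lies in $\Gamma$ by analytic continuation.

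(2) The group $\Gamma$ is discrete, as $\Phi$ is injective on $B$. We have $\Iso=N\rtimes K$, where $K$ is the stabilizer of $0$. The group $K$ is compact, and it acts faithfully on $N\simeq\Sigma$. A theorem of Auslander \cite{Au} states that a discrete cocompact subgroup of such a group meets $N$ in a cocompact lattice, which has finite index in it. So we need only show that $\Gamma$ is cocompact.

Suppose not. By properness, there are $n_1,n_2,\ldots\in N$ such that the sets $\Gamma n_j(B)$ are pairwise disjoint. By Lemma~\ref{lem:normal}, we may assume that $\Phi n_j$ converges to a similarity $\Psi$, and $\Psi$ has a regular point $z\in B\cap\Sigma$. For large $j$, the map $\Phi n_j$ has a regular point $z_j\in B$ with $\Phi(n_jz_j)=\Psi(z)\in J$. By (1), the points $n_jz_j$ lie in one $\Gamma$-orbit. This is a contradiction.
\end{proof}

\begin{Proposition}\label{prop:unif}
The quotient $M=\Lambda\backslash\CC^k$ is a torus torsor over an abelian variety, and $\Phi$ induces a uniformization $\pi:M\to M/F\hookrightarrow X$. Every $\gamma\in\Sim$ with $\gamma\Lambda\gamma^{-1}\subseteq\Lambda$ induces an affine map of $M$.
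\end{Proposition}

\begin{proof}
By \eqref{eqn:lift} there is a lift $\widehat\Phi$ with $G\circ\widehat\Phi=u$. Add a coordinate $\zeta_0$ and put $\widetilde\Phi=e^{-\zeta_0}\widehat\Phi$. Let $\widetilde N$ be the group defined by \eqref{eqn:N} with $(H,H_0)$ in place of $H$. It is a central extension of $N$ by $\sqrt{-1}\RR$, and it preserves $G\circ\widetilde\Phi=u-\re\zeta_0$.

A lift to $\widetilde N$ of an element of $\Lambda$ multiplies $\widetilde\Phi$ by a holomorphic function of modulus one, hence by a constant. So the stabilizer $\widetilde\Lambda$ of $\widetilde\Phi$ in $\widetilde N$ is an extension of $\Lambda$ by $2\pi\sqrt{-1}\ZZ$. It is thus a lattice in $\widetilde N$.

Because $H_0$ is definite, the center of $\widetilde N$ is $\sqrt{-1}\RR^{b+1}$. A lattice in a simply connected nilpotent Lie group meets the center in a lattice, and projects to a lattice modulo the center \cite[Chapter~II]{Ra}. Therefore $\Lambda''=\Lambda\cap\sqrt{-1}\RR^b$ is a lattice in $\sqrt{-1}\RR^b$, and the image $\Lambda'$ of $\Lambda$ in $\CC^a$ is a lattice. So $M$ is a holomorphic torsor under $\TT=\CC^b/\Lambda''\simeq(\CC^\times)^b$ over the compact complex torus $Y=\CC^a/\Lambda'$.

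\begin{Claim}
$Y$ is an abelian variety, and the induced map $\pi:M\to X$ is algebraic.
\end{Claim}

\begin{proof}
The group $\Lambda''$ acts on $\widehat\Phi$ by a unitary character. Hence
\[
\widehat\Phi(z,\zeta)=\sum_m\vartheta_m(z)e^{\langle m,\zeta\rangle},
\]
where the $\vartheta_m$ are entire and $m$ runs over a translate of a lattice in $\RR^b$. The formula for Fourier coefficients and \eqref{eqn:lift} give $\Vert\vartheta_m(z)\Vert e^{\langle m,s\rangle}\leq C(z)e^{\nu(s)}$ for all $s\in\RR^b$. So $\vartheta_m=0$ for $m\notin P$, and the sum is finite.

It follows that $\pi$ extends meromorphically to the associated $(\PP^1)^b$-bundle $\overline M$ over $Y$. As $\pi$ has rank $k$, the manifold $\overline M$ is Moishezon, and so is its image $Y$. A Moishezon torus is an abelian variety. Now $M$ and $\pi$ are algebraic by GAGA.
\end{proof}

An element $\gamma$ of $\Sim$ has the form $(z,\zeta)\mapsto(\gamma_1z+v,\gamma_2\zeta+Q(z))$, with $\gamma_1$ and $\gamma_2$ linear and invertible. If $\gamma\Lambda\gamma^{-1}\subseteq\Lambda$, then $\gamma_1$ and $\gamma_2$ induce isogenies of $Y$ and $\TT$. The induced map of $M$ amounts to an isomorphism between two $\TT$-torsors over $Y$. It is therefore algebraic, and it is affine. In particular, $F$ acts by affine automorphisms.

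The map $\pi$ is finite and \'etale over a dense Zariski open subset of $\Xr$, and this subset meets $J$. By (1) of Lemma~\ref{lem:lattice}, the fiber over a point of the intersection is a single $F$-orbit. So $M/F\to X$ is birational. As $X$ is normal, Zariski's main theorem will complete the proof once we know that $\pi$ is quasi-finite.

Let $C$ be the normalization of a curve contracted by $\pi$. The function $\nu\circ r$ and the form $dd^cH_0$ descend to $M$, and on $C$ we have $dd^c(\nu\circ r)=-dd^cH_0\leq0$. A non-negative superharmonic function on an algebraic curve is constant. Hence $\nu\circ r$ is constant and $dd^cH_0=0$ on $C$. The second fact puts the curve in a fiber of $M\to Y$. The first shows that it is bounded in this fiber $(\CC^\times)^b$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $g$ be polarized of degree $e$ with $T_g=T$. Then $g\Phi$ is a similarity of ratio $e$. By Lemma~\ref{lem:normal} and Conventions and terminology~\ref{CT:current}, it has a regular point in $\Sigma$ whose image lies in the open subset of $\Xr$ over which $\pi$ is finite and \'etale. At this point a branch of $\Phi^{-1}g\Phi$ is defined, and it extends to some $\gamma\in\Sim$ by Theorem~\ref{thm:extend}. Thus $g\Phi=\Phi\gamma$.

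For $\delta\in\Gamma$ we get $\Phi\gamma\delta=g\Phi\delta=\Phi\gamma$, so $\gamma\Gamma\gamma^{-1}\subseteq\Gamma$. Since $N$ is normal in $\Sim$, also $\gamma\Lambda\gamma^{-1}\subseteq\Lambda$. By Proposition~\ref{prop:unif}, $g$ lifts through $\pi$.
\end{proof}

\subsection{Independent degrees and canonical heights}
The two endomorphisms need not even act on the same variety.

\begin{Theorem}\label{thm:two}
Let $f$ and $g$ be polarized endomorphisms of $(X,L)$ and $(X',L')$, of multiplicatively independent degrees $d$ and $e$. Let $\theta$ be a biholomorphism from an open subset of $\Xr$ meeting $J_f$ onto an open subset of $X'_{\mathrm{reg}}$, such that $\theta^*T_g=cT_f$ for some $c>0$. Then $f$ and $g$ both satisfy the hypothesis of Theorem~\ref{thm:local}. In particular, both are exceptional.
\end{Theorem}

\begin{proof}
By symmetry it suffices to treat $f$. The image of $\theta$ meets $J_g$, so it contains a repelling point $y\in J_g$ of some period $p$. Let $g_0$ be the inverse branch of $g^p$ fixing $y$. Choose a small connected neighborhood $V$ of $y$ with $g_0(V)\subseteq V$, and put $U=\theta^{-1}(V)$.

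For $j\geq1$, choose $n_j$ so that $t_j=d^{n_j}/e^{pj}$ lies in $[1,d)$, and set
\[
\tau_j=f^{n_j}\circ\theta^{-1}\circ g_0^{\,j}\circ\theta:U\to X.
\]
Then $\tau_j^*T_f=t_jT_f$. The $t_j$ are pairwise distinct because $d$ and $e$ are multiplicatively independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $T_f=T_g$ by (a) of Conventions and terminology~\ref{CT:YZ}. Apply Theorem~\ref{thm:two} with $\theta=\id$, and then Theorem~\ref{thm:local}. By (a) again, every polarized endomorphism with measure $\mu_f$ has Green current $T_f$, so it lifts through the same uniformization.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}, $\mu_f\neq\mu_g$. So (1) follows from (b) of Conventions and terminology~\ref{CT:YZ}. Suppose that (2) fails. There are only countably many subvarieties over $\overline\QQ$, so there is a generic sequence along which both heights tend to $0$. Then (c) gives $\mu_f=\mu_g$, a contradiction.

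For the last assertion, note that $\Prep(f)$ is Zariski dense by Conventions and terminology~\ref{CT:repelling}. So the degrees in question are all multiplicatively dependent on $d$. They are therefore powers of the smallest integer of which $d$ is a power.
\end{proof}

\begin{Remark}
(1) If $f$ and $g$ commute, then $e^{-1}g^*T_f$ satisfies the same invariance equation as $T_f$, has the same class, and has continuous potentials. It therefore equals $T_f$, and $T_f=T_g$. So Theorem~\ref{thm:main} applies in particular to commuting pairs, on any normal projective variety.

(2) An affine map is finite and \'etale. If $f$ lifts through $\pi$, then $f$ restricts to a finite self-map of $\pi(M)$, so $f^{-1}(\pi(M))=\pi(M)$. It follows that all iterates of $f$ are \'etale over the fixed open set over which $\pi$ is finite and \'etale. Hence Corollary~\ref{cor:main} applies to every endomorphism of $\PP^k$ whose post-critical set is Zariski dense.
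\end{Remark}

\begin{Example}\label{ex:torsor}
The following maps are known (cf.\ \cite{BL,DS}). Let $Y$ be an elliptic curve, and let $\ell_m$ be the Latt\`es map of degree $m^2$ induced on $\PP^1=Y/\{\pm1\}$ by multiplication by $m\geq2$. The $\ell_m$ have the same Green current. So they have homogeneous lifts $F_m:\CC^2\to\CC^2$ with $G_0\circ F_m=m^2G_0$ for one Green function $G_0$.

Each $F_m$ extends to an endomorphism of $\PP^2$ whose Green current is $dd^c\max(G_0,0)$ on $\CC^2$. Thus $F_2$ and $F_3$ have the same equilibrium measure, and their degrees $4$ and $9$ are multiplicatively independent. They lift through
\[
M=Y\times_{\PP^1}(\CC^2\setminus\{0\})\longrightarrow M/\{\pm1\}=\CC^2\setminus\{0\}\hookrightarrow\PP^2.
\]
Here $M$ is the $\CC^\times$-torsor of a line bundle of degree $-2$ on $Y$. It is not a semi-abelian variety, and the corresponding group $N$ is the Heisenberg group.
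\end{Example}

\end{document}
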